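\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A Beurling--Lax theorem for weighted Dirichlet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the invariant subspaces of every superharmonically weighted Dirichlet space, and of every analytic two-isometry of finite multiplicity, are in bijection with the inner solutions of a quasilinear elliptic equation. This yields a necessary and sufficient condition for cyclicity, which also holds for regular B\'ekoll\'e--Bonami weights. As an application, the Brown--Shields criterion fails on a generic compact set, and the sets on which it holds do not form a Borel family.
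\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $W$ be a smooth function on the unit disk $\DD$ whose values are positive definite $n\times n$ matrices. We write $W[\xi]:=\la W\xi,\xi\ra$ and $\Delta:=\partial\bar\partial$, and we denote the Green potential of a function $\phi$ by
$$
G\phi(a):=\frac1\pi\int_\DD\phi(z)\log\Bigl|\frac{1-\bar az}{z-a}\Bigr|^2\,dA(z)\quad(a\in\DD),
$$
where $dA$ is area measure. For holomorphic $f:\DD\to\CC^n$, set $D_f:=G(W[f'])$. The \emph{weighted Dirichlet space} $\cD_W$ is the Hilbert space of those $f$ for which
$$
\|f\|^2:=|f(0)|^2+D_f(0)<\infty.
$$

We consider two types of weights. A weight is of \emph{type A} if
$$
W(z)=I+\int_{\overline\DD}\frac{d\mu(\zeta)}{|1-\bar\zeta z|^2},
$$
where $\mu$ is any finite positive matrix-valued measure. For $n=1$ this gives, up to equivalence of norms, all the superharmonically weighted Dirichlet spaces \cite{Al,BEEH}. For $\mu$ carried by the circle $\TT$ it gives the spaces $\cD(\mu)$. By theorems of Richter \cite{Ri} and Olofsson \cite{Ol}, the shifts on these spaces model all the analytic two-isometries $T$ with $\dim\ker T^*=n$.

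A weight is of \emph{type B} if $W=wI$, where $w$ is a regular B\'ekoll\'e--Bonami weight for the measure $dA_1:=(1-|z|^2)\,dA$. This means that, for some constant $c$, we have $w(z)\le cw(z')$ whenever the pseudo-hyperbolic distance from $z$ to $z'$ is at most $1/2$, and
\begin{equation}\label{E:BB}
\int_{B}w\,dA_1\int_{B}\frac{dA_1}{w}\le ct^6
\end{equation}
for all sets $B=B(\zeta,t):=\{z\in\DD:|z-\zeta|<t\}$ with $\zeta\in\TT$ and $t>0$. The weights $(1-|z|^2)^{\alpha-1}$, where $-1<\alpha<3$, are examples. For $n=1$ they define the standard spaces $\cD_\alpha$, among them the Dirichlet space $\cD_0$, the Hardy space $\cD_1$ and the Bergman space $\cD_2$.

A closed subspace $M\subset\cD_W$ is \emph{invariant} if $zM\subset M$. The invariant subspace generated by $f$ is denoted by $[f]$, and $f$ is \emph{cyclic} if $[f]=\cD_W$. Brown and Shields \cite{BS} conjectured that an outer function is cyclic in $\cD_0$ as soon as its boundary zero set has capacity zero. El-Fallah, Kellay and Ransford \cite{EKR1,EKR2} proved this, together with its analogue in $\cD_\alpha$ for $0<\alpha<1$, when $|f|$ is continuous on $\overline\DD$ and its zeros lie in a generalized Cantor set of capacity zero. The conjecture has recently been disproved by Chen, Fang and Guo \cite{CFG}, and Malman \cite{Ma} has given smooth counterexamples.

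This leaves the question of what does determine the cyclic functions and the invariant subspaces. Our answer is in terms of the equation
\begin{equation}\label{E:pde}
(W+\kappa)\,\Delta\kappa=|\partial\kappa|^2,\qquad\kappa\ge0.
\end{equation}

\begin{thm}\label{T:cyclic}
Let $n=1$, let $W$ be of type A or B, and let $f\in\cD_W$ have no zeros in $\DD$. Then $f$ is cyclic if and only if $\kappa=0$ is the only solution of \eqref{E:pde} in $\DD$ such that
$$
\lim_{r\to1}\int_\TT\kappa(r\zeta)|f(r\zeta)|^2\,|d\zeta|=0.
$$
Moreover, the solutions $\kappa_r$ of \eqref{E:pde} in $r\DD$ with boundary values $D_f/|f|^2$ decrease, as $r\to1$, to a solution $\kappa_f$, and
\begin{equation}\label{E:dist}
\frac{\kappa_f(0)}{1+\kappa_f(0)}\le\dist(1,[f])^2\le C_W\frac{\kappa_f(0)}{1+\kappa_f(0)}.
\end{equation}
The function $f$ is cyclic if and only if $\kappa_f(0)=0$.
\end{thm}

Here and below, $C_W\ge1$ depends only on $W$. For type A it is an absolute constant.

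Theorem~\ref{T:cyclic} is a consequence of our main result, which describes the invariant subspaces for every $n$. It requires a vector-valued version of \eqref{E:pde}. Let $V$ be a holomorphic subbundle of $\DD\times\CC^n$ of rank $m\ge1$. Sections of $V$ are always holomorphic. A \emph{form} on $V$ is a smooth field of positive semidefinite Hermitian forms $\kappa_z$ on the fibers $V_z$, defined for $z$ outside a discrete set $Z$ (a set with no accumulation point in $\DD$). Equalities and inequalities between forms are understood outside a discrete set. For a section $f$, we denote by $\kappa[f]$ the function $z\mapsto\kappa_z(f(z),f(z))$.

We call $\kappa$ a \emph{subsolution} if
\begin{equation}\label{E:sub}
\Delta(\kappa[f])+W[f']\ge0\quad\text{off }Z
\end{equation}
for all local sections $f$. It is a \emph{solution} if, in addition, for each $z\notin Z$ and $\xi\in V_z$, equality holds at $z$ for some local section with $f(z)=\xi$. When $V=\DD\times\CC^n$, completing the square in $f'$ shows that this is the matrix equation
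$$
\Delta\kappa=\bar\partial\kappa\,(W+\kappa)^{-1}\,\partial\kappa,
$$
which reduces to \eqref{E:pde} for $n=1$. A solution $\kappa$ is \emph{inner} if:
\begin{itemize}
\item it has \emph{integral poles}, that is, near each $z_0\in Z$ there are sections $e_1,\dots,e_m$ such that $(I+\kappa)[\sum c_je_j]\asymp|c|^2$ for $c\in\CC^m$, uniformly in a punctured neighborhood of $z_0$;
\item every subsolution $k$ on $V$ such that $k\le C\kappa$ for some constant $C$ satisfies $k\le\kappa$.
\end{itemize}
For a subsolution $\kappa$, let $M_\kappa$ be the set of sections $f\in\cD_W$ of $V$ such that $\kappa[f]$ is bounded near each point of $Z$ and
$$
\lim_{r\to1}\int_\TT\kappa[f](r\zeta)\,|d\zeta|=0.
$$

Finally, a subspace $M$ has the \emph{division property} if, for all $a$ outside a discrete set, $f\in M$ and $f(a)=0$ imply $f/(z-a)\in M$. For a nonzero invariant subspace and $n=1$, this is the familiar condition that $M$ have index one.

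\begin{thm}\label{T:main}
Let $W$ be of type A or B.
\begin{itemize}
\item[(i)] The map $\kappa\mapsto M_\kappa$ is a bijection from the inner solutions onto the nonzero invariant subspaces of $\cD_W$ with the division property.
\item[(ii)] If $W\ge cI$ for some $c>0$, in particular if $W$ is of type A, then every invariant subspace has the division property.
\item[(iii)] If $\kappa,\kappa'$ are inner solutions on $V,V'$, then $M_\kappa\subset M_{\kappa'}$ if and only if $V\subset V'$ and $\kappa'\le\kappa$ on $V$.
\item[(iv)] If $\kappa$ is an inner solution, $a\notin Z$ and $\xi\in V_a$, then
$$
\kappa_a[\xi]\le\min\{D_f(a):f\in M_\kappa,\ f(a)=\xi\}\le C_W\,\kappa_a[\xi].
$$
\end{itemize}
\end{thm}

The terminology comes from the case $n=1$, $W=1$. There \eqref{E:pde} says that $\log(1+\kappa)$ is harmonic, so the solutions with integral poles are the functions $|\theta|^{-2}-1$, with $\theta\not\equiv0$ holomorphic and $|\theta|\le1$. Such a solution is inner exactly when $\theta$ is, and then $M_\kappa=\theta H^2$. In this case Theorem~\ref{T:main} is Beurling's theorem.

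\begin{cor}\label{C:main}
Let $W$ be of type A or B.
\begin{itemize}
\item[(i)] Let $M$ be an invariant subspace with the division property. If $h\in\cD_W$ and $h=\sum_1^Nc_jf_j$, where $f_j\in M$ and the $c_j$ are bounded functions on $\DD$, not necessarily holomorphic, then $h\in M$.
\item[(ii)] Let $n=1$. Some nonzero $f\in\cD_W$ vanishes on a given discrete set $Z$ if and only if \eqref{E:pde} has a solution in $\DD\setminus Z$ such that $\kappa(z)\asymp|z-a|^{-2}$ near each $a\in Z$.
\end{itemize}
\end{cor}

The criterion of Theorem~\ref{T:cyclic} is not a geometric condition on the boundary zeros, but it can be tested by the maximum principle. We use it to show that the approach through zero sets has an intrinsic limit. Let $\cK$ be the space of nonempty compact subsets of $\TT$ with the Hausdorff metric, and let $E_t$ be the set of points of $\TT$ within arclength distance $t$ of $E$. Call $E\in\cK$ \emph{clustered} if, for arbitrarily small $\ell$, it is covered by arcs of length $\ell$ contained in $E_{\exp(-1/\ell)}$.

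\begin{thm}\label{T:generic}
\begin{itemize}
\item[(i)] Every clustered set contains the zero set of an outer function in $A^\infty(\DD)$ which is cyclic in none of the spaces $\cD_\alpha$, $0\le\alpha<1$.
\item[(ii)] The clustered sets form a residual subset of $\cK$.
\item[(iii)] If a Borel, or merely analytic, subset of $\cK$ contains all the countable members of $\cK$, then one of its members contains a clustered set.
\end{itemize}
\end{thm}

A generic compact set has logarithmic capacity zero, so the Brown--Shields criterion fails generically. On the other hand, an outer function in $\cD_\alpha$ with continuous modulus and countably many boundary zeros is cyclic (see \cite{HS,RS1} for $\alpha=0$ and \cite[Theorem~2]{BEEH} for $0<\alpha<1$). Hence the compact sets that may replace the Cantor sets in the theorem of \cite{EKR2} do not form a Borel family. Neither do the Bergman--Smirnov exceptional sets of Hedenmalm and Shields \cite{HS}, since they include the countable sets and force cyclicity in $\cD_0$.

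The proof of Theorem~\ref{T:main} is organized as follows. All that we need from the weight is a description of the dual of $\cD_W$, given in \S\ref{S:dual}. In \S\ref{S:sub} we check that subsolutions define invariant subspaces. The central step, in \S\ref{S:annih}, goes the other way: a functional annihilating an invariant subspace produces a subsolution, by an explicit formula. In \S\ref{S:dirichlet} we prove a comparison principle and solve the Dirichlet problem. These ingredients are combined in \S\ref{S:completion}, and Theorem~\ref{T:generic} is proved in \S\ref{S:generic}.

The closest earlier descriptions of invariant subspaces are those of Richter and Sundberg \cite{RS1} for harmonic weights and of Bahajji-El Idrissi, El-Fallah, Elmadani and Hanine \cite{BEEH} for superharmonic weights, both for $n=1$. They write $M=\theta H^2\cap[f]$ with $f$ outer, and leave $[f]$ undetermined except in special cases. For complete Pick spaces, McCullough and Trent \cite{MT} represent invariant subspaces as ranges of partially isometric multipliers. A link between invariant subspaces and a nonlinear equation was found by Ivrii \cite{Iv1,Iv2}, following work of Kraus \cite{Kr} on zero sets. It concerns the Gauss curvature equation and the Bergman space $A^2_1=\cD_3$, which lies just outside our range.

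Three ideas are borrowed. The function $u$ of \S\ref{S:annih} is a variant of the generalized continuation of an annihilator, as used in \cite{RS2,ARR}. Equation \eqref{E:pde} was suggested by minimizing $D_f$ over the holomorphic martingales of Varopoulos \cite{Va} in place of holomorphic functions, although no probability appears in the proofs. The pattern of nested clusters in \S\ref{S:generic} comes from \cite{CFG,Ma}.

The letters $C$ and $c$ stand for positive constants whose values may differ at each occurrence. The Poisson integral of a measure $\sigma$ on $\TT$ is denoted by $P\sigma$, normalized so that $P\sigma(0)=\sigma(\TT)$.

\section{Duality for weighted Dirichlet integrals}\label{S:dual}

If $\phi$ is smooth and $G|\phi|$ is finite at one point, then $G\phi$ is smooth, $\Delta G\phi=-\phi$, and
\begin{equation}\label{E:green}
\lim_{r\to1}\int_\TT|G\phi(r\zeta)|\,|d\zeta|=0.
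\end{equation}
The inner products
$$
\la f,h\ra_a:=\la f(a),h(a)\ra+G\la Wf',h'\ra(a)\quad(a\in\DD)
$$
define equivalent norms on $\cD_W$, uniformly for $a$ in compact sets.

We call $W$ \emph{admissible}, with constant $C_W\ge1$, if:
\begin{itemize}
\item[(W1)] $G(W[f])(0)<\infty$ for all $f\in\cD_W$;
\item[(W2)] for each $a\in\DD$ and $h\in\cD_W$, there is a holomorphic $g:\DD\to\CC^n$ such that $G(W^{-1}[g'])(a)\le C_WD_h(a)$ and
$$
G\la Wf',h'\ra(a)=G\la f',g'\ra(a)\quad(f\in\cD_W).
$$
\end{itemize}

\begin{prop}\label{P:adm}
If $W$ is of type A or B, then the weights $W(rz)$, $0<r\le1$, are admissible with a common constant. For type A this constant is absolute.
\end{prop}

\begin{proof}
Let $w$ be a scalar weight of type B with constant $c$. Then $w(rz)$ is of type B with a constant depending only on $c$. Indeed, the regularity condition follows from the Schwarz--Pick lemma. If $t\le4(1-r)$, then $rB(\zeta,t)$ has bounded hyperbolic diameter, and \eqref{E:BB} follows from regularity. If $4(1-r)<t\le2$, it follows from $rB(\zeta,t)\subset B(\zeta,2t)$ and $1-|z|^2\le1-|rz|^2$.

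By the B\'ekoll\'e--Bonami theorem \cite{Be}, condition \eqref{E:BB} implies that the operator
$$
Tv(z):=\int_\DD\frac{|v(\zeta)|}{|1-\bar\zeta z|^3}\,dA_1(\zeta)
$$
is bounded on $L^2(w\,dA_1)$, with a bound depending only on $c$. Let $\tilde w(z):=w(r\varphi(z))$, where $\varphi$ is an automorphism of $\DD$. The substitution $v\mapsto(v\circ\varphi)|\varphi'|^{3/2}$ commutes with $T$, so $T$ is bounded on $L^2(\tilde w\,dA_1)$, uniformly in $r$ and $\varphi$.

Set $d\lambda:=\pi^{-1}\log(1/|z|^2)\,dA$ and
$$
\Pi v(z):=\int_\DD\frac{1+\bar\zeta z}{(1-\bar\zeta z)^3}\,v(\zeta)\,d\lambda(\zeta).
$$
Since $\int|z|^{2j}\,d\lambda=(j+1)^{-2}$, the operator $\Pi$ reproduces the holomorphic functions in $L^1(\lambda)$. Normalize so that $\tilde w(0)=1$. Then $\tilde w\asymp1$ on $\frac34\DD$, and $\int\tilde w\,dA_1\le C$ because $1\le CT1_{\DD/2}$. The inequality
$$
|\Pi v|\le C\,Tv+C\int_{\DD/2}|v|\,d\lambda
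$$
now shows that $\Pi$ is bounded from $L^2(\tilde w\,d\lambda)$ to $L^2(\tilde w\,dA_1)$. These two norms are comparable on holomorphic functions. Thus $\Pi$ is bounded on $L^2(\tilde w\,d\lambda)$, with a bound depending only on $c$.

The weights $w_\zeta(z):=|1-\bar\zeta z|^{-2}$, $|\zeta|\le1$, are of type B with an absolute constant. Regularity is clear. Given $B$ of radius $t\le2$, either $|1-\bar\zeta z|\ge t$ on $B$, in which case $w_\zeta$ is comparable to a constant there, or else $1/w_\zeta\le9t^2$ on $B$, and
$$
\int_Bw_\zeta\,dA_1\le2\int_B\frac{dA(z)}{|1-\bar\zeta z|}\le Ct.
$$
A weight of type A has the form $W[\xi]=|\xi|^2+\int w_\zeta\,|b(\zeta)\xi|^2\,d\nu(\zeta)$, with $\nu$ a finite scalar measure and $b$ a bounded matrix function. As $\Pi$ commutes with constant matrices, we may integrate the scalar estimate with respect to $\nu$.

Thus, for both types, $\Pi$ is uniformly bounded on $L^2(\tilde W d\lambda)$, where $\tilde W:=W(r\varphi)$. Also $\|\tilde W\|$ and $\|\tilde W^{-1}\|$ belong to $L^1(\lambda)$. Given $h\in\cD_{\tilde W}$, there is therefore a function $\gamma$ with $\int\tilde W^{-1}[\gamma]\,d\lambda\le\|\Pi\|^2\int\tilde W[h']\,d\lambda$ and
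$$
\int\la\tilde W\Pi v,h'\ra\,d\lambda=\int\la v,\gamma\ra\,d\lambda\quad(v\in L^2(\tilde Wd\lambda)).
$$
Testing on bounded $v$ of compact support gives $\gamma=\Pi(\tilde Wh')$, which is holomorphic. Taking $g'=\gamma$ and $v=f'$ proves (W2) for $\tilde W$ at $0$, that is, for $W(rz)$ at $\varphi(0)$.

Finally, (W1) is trivial for $r<1$. For $r=1$, integrating the formula $f'(z)=\frac2\pi\int f'(\zeta)(1-\bar\zeta z)^{-3}\,dA_1(\zeta)$ along a radius gives $|f-f(0)|\le CTf'$. This proves (W1) for type B. For type A, apply it to $b(\zeta)f$ and integrate with respect to $\nu$.
\end{proof}

In \S\S\ref{S:sub}--\ref{S:annih} we assume only that $W$ is admissible. By (W1) and the closed graph theorem, a function $\phi$ holomorphic near $\overline\DD$ multiplies $\cD_W$ with norm at most $C(\|\phi\|_\infty+\|\phi'\|_\infty)$. It therefore preserves every invariant subspace. Also $f/(z-a)\in\cD_W$ whenever $f\in\cD_W$ and $f(a)=0$, so multiplication by $z-a$ is bounded below.

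\section{From subsolutions to subspaces}\label{S:sub}

A \emph{module} is a linear subspace $N\subset\cD_W$, not necessarily closed, which is stable under multiplication by all functions $\phi$ holomorphic near $\overline\DD$. A \emph{boundary form} on $N$ is a sesquilinear map $\sigma$ from $N\times N$ to the complex measures on $\TT$, such that $\sigma(f,f)\ge0$ and $\sigma(\phi f,h)=\phi\,\sigma(f,h)$. We set
$$
\cE_f:=D_f+P\sigma(f,f),
$$
and say that $(N,\sigma)$ is \emph{complete} if $N$ is complete in the norm $(|f(0)|^2+\cE_f(0))^{1/2}$. For instance, an invariant subspace with $\sigma=0$ is complete.

\begin{lem}\label{L:sub}
Let $\kappa$ be a subsolution on $V$, and let $X$ be the space of sections $f\in\cD_W$ such that $\kappa[f]$ is bounded near each point of $Z$.
\begin{itemize}
\item[(i)] For $f\in X$, the limit $Q(f):=\lim_{r\to1}\int_\TT\kappa[f](r\zeta)\,|d\zeta|/2\pi$ exists in $[0,\infty]$.
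\item[(ii)] $N_\kappa:=\{f\in X:Q(f)<\infty\}$ is a module with the division property at every $a\notin Z$. The weak* limits
$$
\sigma_\kappa(f,h):=\lim_{r\to1}\kappa(f,h)(r\zeta)\,|d\zeta|/2\pi
$$
exist and define a boundary form on it.
\item[(iii)] $M_\kappa$ is the set of sections $f\in\cD_W$ such that $\kappa[f]\le D_f$ off $Z$. It is an invariant subspace with the division property.
\item[(iv)] If $\kappa$ has integral poles, then $(N_\kappa,\sigma_\kappa)$ is complete.
\end{itemize}
\end{lem}

\begin{proof}
For $f\in X$, the function $s:=\kappa[f]-D_f$ is subharmonic off $Z$ by \eqref{E:sub}, and it is locally bounded. It thus extends to a subharmonic function on $\DD$. Its circular means increase, and by \eqref{E:green} their limit is $Q(f)$. This proves (i).

If $Q(f)<\infty$, then the means of $|s|$ are bounded. By the Riesz decomposition, $s$ is the Poisson integral of a measure minus a Green potential. Hence $\sigma_\kappa(f,f)$ exists and $s\le P\sigma_\kappa(f,f)$. Polarization gives $\sigma_\kappa(f,h)$, and the rest of (ii) follows from $\kappa(\phi f,h)=\phi\,\kappa(f,h)$.

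In particular, $Q(f)=0$ implies $\kappa[f]\le D_f$, and the converse follows from \eqref{E:green}. The inequality $\kappa[f]\le D_f$ is preserved by norm limits, while the condition $Q(f)=0$ is preserved by the module operations and by division. This proves (iii).

Suppose that $\kappa$ has integral poles, and write $f=\sum c_je_j$ near $z_0\in Z$. Then $\kappa[f]$ is bounded near $z_0$ if and only if the $c_j$ are holomorphic at $z_0$. By the maximum principle, this condition is preserved by locally uniform limits, so $X$ is closed. On $X$, the form $Q$ is the supremum of the means of $\kappa[f]-D_f$ over the circles avoiding $Z$, each of which is continuous in $f$. So $Q$ is lower semicontinuous, which gives (iv).
\end{proof}

\section{From annihilators to subsolutions}\label{S:annih}

In this section $N$ is a module with a boundary form $\sigma$, and $V$ is a subbundle of rank $m$ such that $\{f(z):f\in N\}=V_z$ for all $z$ outside a discrete set $Z$. We assume one of the following:
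\begin{itemize}
\item[(a)] $N$ has the division property at every point outside $Z$;
\item[(b)] $\sigma=0$ and $W\ge cI$ for some $c>0$.
\end{itemize}
For $z\notin Z$ and $\xi\in V_z$, we define
\begin{equation}\label{E:H}
H_z[\xi]:=\inf\{\cE_f(z):f\in N,\ f(z)=\xi\}.
\end{equation}

\begin{thm}\label{T:key}
Let $a\notin Z$, $h\in\cD_W$ and $h_0\in N$. Let $g$ be given by \textup{(W2)}, and set
$$
L_f:=G\la f',g'\ra+P\sigma(f,h_0),\qquad S:=G(W^{-1}[g'])+P\sigma(h_0,h_0).
$$
Suppose that $L_f(a)=0$ for all $f\in N$ with $f(a)=0$. Then there are linear functionals $u_z$ on $V_z$, $z\notin Z$, with the following properties.
\begin{itemize}
\item[(i)] $L_f=u(f)$ for $f\in N$, and $u(F)+\la F,g\ra$ is holomorphic off $Z$ for every local section $F$.
\item[(ii)] The form $k[\xi]:=|u(\xi)|^2/S$ is a subsolution, and $k\le H$.
\end{itemize}
\textup{(}If $S\equiv0$, then $u=0$ and we set $k:=0$.\textup{)}
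\end{thm}

\begin{proof}
Green potentials, Poisson integrals, boundary forms and \eqref{E:sub} are all conformally invariant. After composing everything, including $W$, with an automorphism of $\DD$, we may assume that $a=0$.

Since $\Delta\la f,g\ra=\la f',g'\ra$, the function $Y_f:=L_f+\la f,g\ra$ is harmonic for $f\in N$. Write $Y_f(r\zeta)=\sum_{j\in\mathbb Z}y_j(f)r^{|j|}\zeta^j$. We have $Y_{zf}-zY_f=L_{zf}-zL_f$. By \eqref{E:green} and the identity $\sigma(zf,h_0)=\zeta\sigma(f,h_0)$, each Fourier coefficient of this function on the circle $r\TT$ tends to zero as $r\to1$. Hence $y_j(zf)=y_{j-1}(f)$ for all $j$. For $j\ge1$ it follows that
$$
y_{-j}(f)=y_0(z^jf)=L_{z^jf}(0)=0.
$$
Thus $Y_f$ is holomorphic and $Y_{zf}=zY_f$. Consequently $L_{zf}=zL_f$.

We claim that $L_f(b)=0$ whenever $f\in N$, $b\notin Z$ and $f(b)=0$. In case (a) this follows from $L_f=(z-b)L_{f/(z-b)}$. In case (b), choose $f_1,\dots,f_m\in N$ spanning $V_b$ at $b$, and a linear map $R:\CC^n\to\CC^m$ injective on $V_b$. Set $f_0:=f$, and let $\delta$ be the determinant whose columns are $(Rf_j,L_{f_j})$, $0\le j\le m$. The vectors $f_0(z),\dots,f_m(z)$ are linearly dependent for every $z$, so the determinant with columns $(Rf_j,\la f_j,g\ra)$ vanishes. We may therefore replace $L_{f_j}$ by $Y_{f_j}$ in $\delta$, which shows that $\delta$ is holomorphic. On the other hand,
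$$
|\delta|\le C\Bigl(\sum_j|f_j|\Bigr)^m\sum_j|L_{f_j}|.
$$
Here $f_j\in H^2$, because $W\ge cI$, and the means of $|L_{f_j}|$ tend to zero by \eqref{E:green}. By H\"older's inequality, the means of the subharmonic function $|\delta|^{2/(m+2)}$ tend to zero, so $\delta\equiv0$. Evaluation at $b$ proves the claim.

The claim allows us to define $u_z(f(z)):=L_f(z)$. Near $b\notin Z$, a local section can be written $F=\sum_1^mc_jf_j$, with $f_j\in N$ and $c_j$ holomorphic. Then $u(F)+\la F,g\ra=\sum c_jY_{f_j}$, and (i) follows.

The Cauchy--Schwarz inequality gives $|L_f|^2\le\cE_fS$. As $S$ is superharmonic and nonnegative, either $S\equiv0$ and $u=0$, or $S>0$ everywhere. In the latter case $k$ is smooth off $Z$, and $k[f]\le\cE_f$ for $f\in N$, so $k\le H$. For a local section $F$ and a constant $\tau\in\CC$, we have
$$
k[F]\ge2\Re(\tau u(F))-|\tau|^2S.
$$
Given $z_0\notin Z$, choose $\tau$ to give equality at $z_0$. By (i), we have $\Delta u(F)=-\la F',g'\ra$. Hence, at $z_0$,
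$$
\Delta(k[F])\ge-2\Re(\tau\la F',g'\ra)+|\tau|^2W^{-1}[g']\ge-W[F'].
$$
This proves (ii).
\end{proof}

\begin{cor}\label{C:lower}
Suppose that $(N,\sigma)$ is complete. For each $a\notin Z$ and $\xi\in V_a$, there is a subsolution $k\le H$, smooth off $Z$, such that $H_a[\xi]\le C_Wk_a[\xi]$.
\end{cor}

\begin{proof}
We may assume that $H_a[\xi]>0$. By completeness, the infimum in \eqref{E:H} is attained at some $h\in N$. Its minimality is precisely the hypothesis of Theorem~\ref{T:key} with $h_0=h$. We obtain $u_a(\xi)=L_h(a)=H_a[\xi]$, and $S(a)\le C_WH_a[\xi]$ by (W2).
\end{proof}

\begin{cor}\label{C:member}
Suppose that $N$ is closed and $\sigma=0$. If $F\in\cD_W$ is a section of $V$ such that $k[F]\le D_F$ for every subsolution $k\le H$, then $F\in N$.
\end{cor}

\begin{proof}
Fix $a\notin Z$, and let $h$ be orthogonal to $N$ for $\la\cdot,\cdot\ra_a$. Theorem~\ref{T:key} applies with $h_0=0$. The function $u(F)-G\la F',g'\ra$ is harmonic off $Z$, and its modulus is at most $2(SD_F)^{1/2}\le S+D_F$. So it extends harmonically to $\DD$, and it vanishes identically by \eqref{E:green}. Choose $f\in N$ with $f(a)=F(a)$. Then
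$$
\la F,h\ra_a=\la F-f,h\ra_a=G\la F'-f',g'\ra(a)=u_a(F(a)-f(a))=0.
$$
As $h$ was arbitrary, $F\in N$.
\end{proof}

\section{The Dirichlet problem}\label{S:dirichlet}

Here $\Omega$ is a domain with $\overline\Omega\subset\DD$, the weight is any smooth positive definite matrix function near $\overline\Omega$, and $V$ is a subbundle of $\DD\times\CC^n$. We fix $w_0>0$ such that $W\ge w_0I$ on $\overline\Omega$. Since $\Delta|f|^2=|f'|^2$, the left-hand side of \eqref{E:sub} does not change when $(\kappa,W)$ is replaced by $(\kappa+tI,W-tI)$.

\begin{lem}\label{L:comp}
Let $Z\subset\Omega$ be finite. Let $k$ be a subsolution and $\kappa$ a solution on $V$ over $\Omega\setminus Z$. Suppose that $k\le C(I+\kappa)$ near $Z$ and that, for each $\delta>0$, we have $k\le\kappa+\delta I$ outside a compact subset of $\Omega$. Then $k\le\kappa$.
\end{lem}

\begin{proof}
For $0<\delta<1$, set $\tilde\kappa:=\kappa+\delta w_0I$, $\tilde k:=(1-\delta)k$ and $\tilde W:=W-\delta w_0I$. Then $\tilde W\ge(1-\delta)W$, so, for the weight $\tilde W$, the form $\tilde k$ is a subsolution and $\tilde\kappa$ is a solution. It suffices to show that $\tilde k\le\tilde\kappa$.

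Choose $\Lambda$ with $\tilde W\le\Lambda\tilde\kappa$ on $V$, and define
$$
s(z):=2-|z|^2+\sum_{a\in Z}\log\frac2{|z-a|},\qquad\psi:=s^\gamma,\qquad\gamma:=\frac1{1+\Lambda}.
$$
Then $\psi>0$, $\psi\to\infty$ at $Z$, and off $Z$ we have
\begin{equation}\label{E:psi}
\Lambda|\partial\psi|^2/\psi+\Delta\psi=-\gamma s^{\gamma-1}<0.
\end{equation}
Suppose that $\tilde k\le\tilde\kappa$ fails. By the hypotheses, the function $(\tilde k_z[\xi]/\tilde\kappa_z[\xi]-1)/\psi(z)$ attains a positive maximum $\epsilon$ at some $z_0\in\Omega\setminus Z$ and $\xi\in V_{z_0}\setminus\{0\}$. With $\phi:=1+\epsilon\psi$, we then have $\tilde k\le\phi\tilde\kappa$, with equality at $(z_0,\xi)$.

Let $f$ be a local section with $f(z_0)=\xi$ and $\Delta(\tilde\kappa[f])+\tilde W[f']=0$ at $z_0$. This expression remains nonnegative when $f$ is replaced by $(1+\tau(z-z_0))f$, for any $\tau\in\CC$. Its first variation in $\tau$ therefore vanishes, which gives $\partial(\tilde\kappa[f])=-\la\tilde Wf',f\ra$ at $z_0$. The function $\phi\tilde\kappa[f]-\tilde k[f]$ has a minimum at $z_0$, so at this point
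\begin{align*}
0&\le\Delta(\phi\tilde\kappa[f])+\tilde W[f']\\
&=-(\phi-1)\tilde W[f']-2\Re\bigl(\bar\partial\phi\,\la\tilde Wf',f\ra\bigr)+\tilde\kappa[f]\Delta\phi\\
&\le\frac{|\partial\phi|^2}{\phi-1}\tilde W[f]+\tilde\kappa[f]\Delta\phi
\le\epsilon\bigl(\Lambda|\partial\psi|^2/\psi+\Delta\psi\bigr)\tilde\kappa[f].
\end{align*}
This contradicts \eqref{E:psi}.
\end{proof}

\begin{prop}\label{P:exist}
\begin{itemize}
\item[(i)] If $\partial\Omega$ is smooth, then every smooth positive semidefinite form on $V$ over $\partial\Omega$ extends continuously to a unique solution over $\Omega$.
\item[(ii)] The limit of a decreasing sequence of solutions over $\Omega$ is a solution.
\end{itemize}
Here the solutions have no singular points.
\end{prop}

\begin{proof}
Holomorphic vector bundles over $\DD$ are trivial, so $V_z=\Theta(z)\CC^m$, where $\Theta$ is a holomorphic $n\times m$ matrix of rank $m$ at each point of $\DD$. Write $\kappa[\Theta h]=\la Kh,h\ra$, and set $A_0:=\Theta^*W\Theta$, $A_1:=\Theta^*W\Theta'$ and $A_2:=\Theta'^*W\Theta'$. For $f=\Theta h$, the left-hand side of \eqref{E:sub} equals
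$$
\la(K+A_0)h',h'\ra+2\Re\la(\partial K+A_1)h,h'\ra+\la(\Delta K+A_2)h,h\ra.
$$
Minimizing over $h'$, we see that $\kappa$ is a solution if and only if
\begin{equation}\label{E:K}
\Delta K=(\partial K+A_1)^*(K+A_0)^{-1}(\partial K+A_1)-A_2.
\end{equation}

(i) Uniqueness follows from Lemma~\ref{L:comp}. For existence, let $K_0$ be the boundary data. For $0\le t\le1$, consider \eqref{E:K} for the frame $\Theta_t(z):=\Theta(tz)$, with boundary data $tK_0$. Fix $\eta>0$ such that $\eta I\le\frac12w_0\Theta_t^*\Theta_t$ on $\overline\Omega$ for all $t$. We claim that all Hermitian solutions $K\in C^1(\overline\Omega)$ with $K\ge-\eta I$ satisfy $K\ge0$ and $\|K\|_{C^1}<\rho$, where $\rho$ is independent of $t$.

Such a $K$ is smooth in $\Omega$ by elliptic regularity. For the weight $W-\frac12w_0I$, the form $\kappa+\frac12w_0I$ is a solution and $\frac12w_0I$ is a subsolution. Lemma~\ref{L:comp} gives $K\ge0$. Also $\Delta K\ge-A_2$, so $K$ is uniformly bounded above.

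Suppose that there are solutions $K_j$ with $\rho_j:=\max|\nabla K_j|=|\nabla K_j(z_j)|\to\infty$. The functions $K_j(z_j+z/\rho_j)$ are uniformly bounded, and so are their gradients and, by \eqref{E:K}, their Laplacians. By the interior and boundary $W^{2,p}$ estimates \cite[Chapter~9]{GT}, a subsequence converges locally in $C^1$, up to the boundary, to a bounded function $K\ge0$ with $|\nabla K(0)|=1$. This limit is defined either on the plane, or on a closed half-plane with constant boundary values. For some constant matrix $A>0$, the function $J:=K+A$ satisfies $\Delta J=\bar\partial J\,J^{-1}\partial J$. Hence each function $\la J\xi,\xi\ra$ is bounded and subharmonic, and $\log\det J$ is bounded and harmonic. In the plane, the first property forces $J$ to be constant. In a half-plane with boundary value $J_0$, the two properties give $J\le J_0$ and $\det J=\det J_0$, so again $J$ is constant. This contradiction proves the claim.

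Let $\mathcal O$ be the open set of Hermitian $K\in C^1(\overline\Omega)$ with $K>-\eta I$ and $\|K\|_{C^1}<\rho$. For $K\in\overline{\mathcal O}$, let $\Phi_t(K)$ be the function with boundary values $tK_0$ whose Laplacian is the right-hand side of \eqref{E:K} for $\Theta_t$. This is a compact homotopy, and by the claim it has no fixed point on $\partial\mathcal O$. For $t=0$ we have $A_1=A_2=0$. A fixed point of $\Phi_0$ is then nonnegative and subharmonic with zero boundary values, so it is $0$. As $\Phi_0(K)=O(\|K\|_{C^1}^2)$, its Leray--Schauder index is $1$. Therefore $\Phi_1$ has a fixed point.

(ii) The matrices $K_j$ are locally uniformly bounded. If $U$ is a closed disk in $\Omega$, then the numbers $\max_U\dist(z,\partial U)|\nabla K_j(z)|$ are bounded too. Otherwise, rescaling by $|\nabla K_j(z_j)|$ about points $z_j$ where the maximum is attained would give, as above, a nonconstant bounded solution $J$ in the plane. Equation \eqref{E:K} and elliptic estimates now bound all derivatives of the $K_j$ locally, and we can pass to the limit.
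\end{proof}

\section{Completion of the proofs of Theorems~\ref{T:cyclic} and~\ref{T:main}}\label{S:completion}

From now on $W$ is of type A or B, and $C_W$ is the constant of Proposition~\ref{P:adm}.

Let $M\ne\{0\}$ be an invariant subspace. The spaces $\{f(z):f\in M\}$ have their maximal dimension $m$ outside a discrete set $Z$. They extend across $Z$ to a holomorphic subbundle $V_M$, as one sees by removing the common zeros of the Pl\"ucker coordinates of $m$ generically independent elements of $M$. Let $H_M$ be the form \eqref{E:H} for $N=M$ and $\sigma=0$. By Lemma~\ref{L:sub}(iii), for every subsolution $k$ on $V_M$,
\begin{equation}\label{E:galois}
M\subset M_k\iff k\le H_M.
\end{equation}

\begin{prop}\label{P:kappaM}
Suppose that $M$ has the division property, or that $W\ge cI$. Then there is a largest subsolution $\kappa_M\le H_M$ on $V_M$. It is an inner solution, $H_M\le C_W\kappa_M$, and $M=M_{\kappa_M}$.
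\end{prop}

\begin{proof}
After enlarging $Z$, we are in the setting of \S\ref{S:annih}. The form $H:=H_M$ is smooth off $Z$. Indeed, $\la f,h\ra_a=\la T_af,h\ra_0$ on $M$, where the positive invertible operator $T_a$ depends smoothly on $a$. If $p_a:M\to\CC^m$ is evaluation at $a$ in a frame of $V_M$, then the matrix of $I+H_a$ is $(p_aT_a^{-1}p_a^*)^{-1}$.

Exhaust $\DD\setminus Z$ by smooth domains $\Omega_j$ with $\overline{\Omega_j}\subset\Omega_{j+1}$, and let $\kappa_j$ be the solution over $\Omega_j$ with boundary values $H$. For $f\in M$, the function $\kappa_j[f]-D_f$ is subharmonic in $\Omega_j$ and nonpositive on the boundary. Hence $\kappa_j\le H$. By Lemma~\ref{L:comp}, every subsolution $k\le H$ satisfies $k\le\kappa_j$ over $\Omega_j$, and likewise $\kappa_{j+1}\le\kappa_j$. So $\kappa_M:=\lim\kappa_j$ is a solution off $Z$, by Proposition~\ref{P:exist}(ii), and it is the largest subsolution below $H$. Corollary~\ref{C:lower} gives $H\le C_W\kappa_M$. Corollary~\ref{C:member} and \eqref{E:galois} give $M=M_{\kappa_M}$.

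If $k$ is a subsolution with $k\le C\kappa_M$, then $M_{\kappa_M}\subset M_k$ by the definition of these spaces. Thus $k\le H$ by \eqref{E:galois}, and so $k\le\kappa_M$.

It remains to examine the poles. Given $z_0\in Z$, choose $e_1,\dots,e_m\in M$ whose determinant, in a frame of $V_M$, vanishes at $z_0$ to the least possible order. Let $U$ be a closed disk about $z_0$ containing no other zero of this determinant. By Cramer's rule, every $f\in M$ equals $\sum c_je_j$ with $c_j$ holomorphic on $U$. By the maximum principle, $|c(z)|^2\le C\|f\|^2\le C\la f,f\ra_z$ for $z\in U$. Therefore $|c|^2\le C(I+H)[\sum c_je_j]$ on $U\setminus Z$ for all $c\in\CC^m$. The reverse estimate follows by taking $f=\sum c_je_j$ in \eqref{E:H}. As $\kappa_M\asymp H$, the poles of $\kappa_M$ are integral.
\end{proof}

For the converse we have to construct holomorphic functions from a solution.

\begin{prop}\label{P:functions}
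Let $\kappa$ be a solution on $V$ with integral poles, let $a\notin Z$ and let $\xi\in V_a$. There is $f\in N_\kappa$ with $f(a)=\xi$ and
\begin{equation}\label{E:functions}
D_f(a)+P\sigma_\kappa(f,f)(a)\le C_W\kappa_a[\xi].
\end{equation}
If $\kappa$ is inner, then $f$ can be chosen in $M_\kappa$.
\end{prop}

\begin{proof}
We consider only radii in $(|a|,1)$ whose circles avoid $Z$. Since $W(rz)$ is admissible, the results of \S\S\ref{S:sub}--\ref{S:annih} hold in the disk $r\DD$. Let $N^r$, $\cE^r_f$ and $H^r$ be the objects associated there with $(N_\kappa,\sigma_\kappa)$.

If $f$ is a global section of $V$ such that $\kappa[f]$ is bounded on $r\DD\setminus Z$, then $f\in N^r$, and $\cE_f^r$ extends continuously to $r\overline\DD$ with boundary values $\kappa[f]$. Let $\Theta$ be a global frame of $V$, and let $p$ be a polynomial vanishing only on $Z\cap r\DD$, to sufficiently high order. The columns of $p\Theta$ are sections of this kind. So $N^r$ spans $V$ over $r\DD\setminus Z$ and, for each $\delta>0$, we have $H^r\le\kappa+\delta I$ near $r\TT$. Given $z_0\in Z\cap r\DD$, Hermite interpolation provides sections of the same kind which agree with $e_1,\dots,e_m$ to high order at $z_0$. Testing \eqref{E:H} on their linear combinations shows that $H^r\le C(I+\kappa)$ near $z_0$.

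By Lemma~\ref{L:comp}, the subsolutions $k\le H^r$ furnished by Corollary~\ref{C:lower} satisfy $k\le\kappa$. Hence $H^r\le C_W\kappa$, and there is $f_r\in N^r$ with $f_r(a)=\xi$ and $\cE^r_{f_r}(a)\le C_W\kappa_a[\xi]$.

For $s<r$, the Riesz representation shows that $\cE^s_{f_r}(a)-\kappa_a[\xi]$ is the value at $a$ of the Green potential in $s\DD$ of the nonnegative function $\Delta(\kappa[f_r])+W[f_r']$. So $\cE^s_{f_r}(a)$ increases with $s$, and its limit as $s\to r$ is $\cE^r_{f_r}(a)$. The bound on the weighted Dirichlet integrals makes $(f_r)$ a normal family. Let $f$ be a locally uniform limit along a sequence $r\to1$. As in the proof of Lemma~\ref{L:sub}(iv), the function $\kappa[f]$ is bounded near each point of $Z$. Also $f(a)=\xi$, and $\cE^s_f(a)\le C_W\kappa_a[\xi]$ for all $s$. Letting $s\to1$, we get $f\in N_\kappa$ and \eqref{E:functions}.

Now suppose that $\kappa$ is inner. By what we have just proved, $N_\kappa$ spans $V$ off $Z$. For $t\ge1$, let $H^{(t)}$ be the form \eqref{E:H} for the complete pair $(N_\kappa,t\sigma_\kappa)$. By \eqref{E:functions}, we have $H^{(t)}\le tC_W\kappa$. Since $\kappa$ is inner, every subsolution below $H^{(t)}$ lies below $\kappa$. Corollary~\ref{C:lower} thus improves the estimate to $H^{(t)}\le C_W\kappa$. So there are $f_t\in N_\kappa$ with $f_t(a)=\xi$ and
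$$
D_{f_t}(a)+tP\sigma_\kappa(f_t,f_t)(a)\le C_W\kappa_a[\xi].
$$
They are bounded in the Hilbert space $N_\kappa$. A weak cluster point $f$ as $t\to\infty$ satisfies $f(a)=\xi$, \eqref{E:functions} and $\sigma_\kappa(f,f)=0$. In particular $f\in M_\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\kappa$ be an inner solution on $V$, and set $M:=M_\kappa$. By Lemma~\ref{L:sub}, this is an invariant subspace with the division property. Proposition~\ref{P:functions} and \eqref{E:galois} show that $M\ne\{0\}$, that $V_M=V$ and that $\kappa\le H_M\le C_W\kappa$. This is (iv). It follows that $\kappa\le\kappa_M\le C_W\kappa$, and, since $\kappa$ is inner, $\kappa_M=\kappa$. So the map $\kappa\mapsto M_\kappa$ is injective. It is surjective by Proposition~\ref{P:kappaM}, and (i) is proved. The same proposition, with Lemma~\ref{L:sub}(iii), gives (ii).

In (iii), sufficiency is clear. If $M=M_\kappa\subset M_{\kappa'}$, then $V=V_M\subset V'$, and the restriction of $\kappa'$ to $V$ is a subsolution below $H_M$. It therefore lies below $\kappa_M=\kappa$.
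\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cyclic}]
The subspace $M:=[f]$ has the division property at every $a\in\DD$. Indeed, if $p_jf\to h$ with $p_j$ polynomials and $h(a)=0$, then $p_j(a)\to0$, and so $(p_j-p_j(a))f/(z-a)\to h/(z-a)$. Thus Proposition~\ref{P:kappaM} applies, with $Z$ empty.

The function $\kappa_r|f|^2-D_f$ is subharmonic in $r\DD$ and vanishes on the boundary, so $\kappa_r\le D_f/|f|^2$. By \S\ref{S:dirichlet}, the $\kappa_r$ decrease to a solution $\kappa_f$. Since $\kappa_M\le H_M\le D_f/|f|^2$, Lemma~\ref{L:comp} gives $\kappa_M\le\kappa_f$. Conversely, $f\in M_{\kappa_f}$, so $\kappa_f\le H_M$ by \eqref{E:galois}. Hence $\kappa_f=\kappa_M$. With $\beta:=(H_M)_0[1]$, we have
$$
\dist(1,M)^2=\min_{\xi\in\CC}\bigl(|1-\xi|^2+\beta|\xi|^2\bigr)=\frac{\beta}{1+\beta},
$$
and \eqref{E:dist} follows from $\kappa_f(0)\le\beta\le C_W\kappa_f(0)$.

If $f$ is cyclic and $\kappa$ is a solution with $f\in M_\kappa$, then $1\in M_\kappa$, and so $\kappa\le D_1=0$. If every such solution vanishes, then in particular $\kappa_f(0)=0$. Finally, if $\kappa_f(0)=0$, then $1\in M$ by \eqref{E:dist}. Thus $H_M=0$, so $\kappa_M=0$ and $M=M_{\kappa_M}=\cD_W$.
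\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
In (i) we may assume that $M=M_\kappa$. Then $h$ is a section of $V$ and $\kappa[h]\le C\sum\kappa[f_j]$, so $h\in M_\kappa$. In (ii), sufficiency follows from the first part of Proposition~\ref{P:functions}. Conversely, suppose that $M:=\{f\in\cD_W:f|_Z=0\}$ is nonzero. It has the division property off $Z$. Dividing out extra zeros shows that its common zeros are exactly the points of $Z$, and that they are simple. By the proof of Proposition~\ref{P:kappaM}, the solution $\kappa_M$ has the required poles.
\end{proof}

\section{Generic zero sets}\label{S:generic}

We now prove Theorem~\ref{T:generic}. Besides Theorem~\ref{T:cyclic}, we need just one observation about \eqref{E:pde}. If $W\ge w$ on an open set, where $w$ is a positive constant, then on that set
\begin{equation}\label{E:super}
\Delta\log\Bigl(1+\frac\kappa w\Bigr)=\frac{|\partial\kappa|^2}{w+\kappa}\Bigl(\frac1{W+\kappa}-\frac1{w+\kappa}\Bigr)\le0.
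\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:generic}\,\textup{(i)}]
Let $E$ be clustered. We construct finite sets $F_j\subset E$ and numbers $\ell_j,\delta_j$, starting from $\delta_0:=1/10$ and a singleton $F_1$. Given $F_j$ and $\delta_{j-1}\le4^{1-j}/10$, take a length $\ell_j$ as in the definition of a clustered set, and define $\delta_j$ by
\begin{equation}\label{E:delta}
\ell_j\log(\delta_{j-1}/\delta_j)=j\delta_{j-1}.
\end{equation}
Since $j\delta_{j-1}<1$, we can choose $\ell_j$ so small that
$$
2e^{-1/\ell_j}\le\delta_j\le\ell_j\le\delta_{j-1}/4
\qquad\text{and}\qquad
\ell_j\,\#F_j\le2^{-j}.
$$
For each $x\in F_j$, select an arc of length $\ell_j$ containing $x$ and contained in $E_{\delta_j/2}$. Let $J_j$ be the union of these arcs. Cut each of them into $\lceil\ell_j/\delta_j\rceil$ equal pieces, and choose a point of $E$ within $\delta_j/2$ of the midpoint of each piece. These points form $F_{j+1}$. Every point of $J_j$ is within $\delta_j$ of $F_{j+1}$, and $\delta_j\,\#F_{j+1}\le2^{1-j}$.

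The Hausdorff distance between $F_j$ and $F_{j+1}$ is at most $2\ell_j$. So the $F_j$ converge to a compact set $F\subset E$, at Hausdorff distance at most $3\ell_j$ from $F_j$. Every point of $J_j$ is within $2\delta_j$ of $F$. The $t$-neighborhood of $F$ has length $\omega(t)\le(6\ell_j+2t)\,\#F_j$, and hence, by \eqref{E:delta},
$$
\int_{\delta_j}^{\delta_{j-1}}\frac{\omega(t)}t\,dt\le(6j+2)\,\delta_{j-1}\,\#F_j\le(6j+2)\,2^{2-j}.
$$
Thus $\int_0\omega(t)\,dt/t<\infty$, that is, $F$ is a Carleson set. By a theorem of Taylor and Williams \cite{TW}, it is the zero set of an outer function in $A^\infty(\DD)$. Let $f$ be the square of this function, so that $|f(z)|\le C\dist(z,F)^2$.

Fix $\alpha\in[0,1)$, and let $W:=(1-|z|^2)^{\alpha-1}$ and $\Gamma_j:=(1-\delta_j)J_j$. Let $\kappa$ be the solution $\kappa_r$ of Theorem~\ref{T:cyclic} for $r=1-\delta_N$. We claim that there is $j_0\ge1$, depending only on $\alpha$, such that, for all large $N$,
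\begin{equation}\label{E:cascade}
\kappa\ge\delta_j^{\alpha-1}\quad\text{on }\Gamma_j\qquad(j_0\le j\le N).
\end{equation}
As $D_f$ is a nonzero Green potential, $D_f(z)\ge c(1-|z|)$. On $\Gamma_N$ we therefore have $\kappa=D_f/|f|^2\ge c\delta_N^{-3}$, which gives \eqref{E:cascade} for $j=N$ if $N$ is large.

Suppose that \eqref{E:cascade} holds for some $j\ge2$. In the annulus
$$
R:=\{1-2\delta_{j-1}<|z|<1-\delta_j\}
$$
we have $W\ge w:=(4\delta_{j-1})^{\alpha-1}$. By \eqref{E:super}, the nonnegative function $v:=\log(1+\kappa/w)$ is superharmonic in $R$. By \eqref{E:delta}, it satisfies $v\ge(1-\alpha)j\delta_{j-1}/\ell_j$ on $\Gamma_j\subset\partial R$. The annulus has width comparable to $\delta_{j-1}$. A point of $\Gamma_{j-1}$ is at distance at least $\frac34\delta_{j-1}$ from $\partial R$, and within $2\delta_{j-1}$ of an arc of $\Gamma_j$ of length comparable to $\ell_j$. The harmonic measure of $\Gamma_j$ in $R$ at such a point is thus at least $c_0\ell_j/\delta_{j-1}$, where $c_0>0$ is absolute. Hence $v\ge c_0(1-\alpha)j$ on $\Gamma_{j-1}$. If $c_0(1-\alpha)j\ge\log5$, we get $\kappa\ge4w\ge\delta_{j-1}^{\alpha-1}$ on $\Gamma_{j-1}$. The claim follows by downward induction.

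Letting $N\to\infty$, we find that $\kappa_f\ge\delta_{j_0}^{\alpha-1}$ on $\Gamma_{j_0}$. So $\kappa_f$ is a nonzero solution with $f\in M_{\kappa_f}$, and $f$ is not cyclic in $\cD_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:generic}\,\textup{(ii)} and \textup{(iii)}]
Let $\cU_N$ be the family of $E\in\cK$ which, for some $\ell<1/N$, are covered by finitely many open arcs of length $\ell$ whose closures lie in the open $e^{-1/\ell}$-neighborhood of $E$. The $\cU_N$ are open and decrease with $N$. They are dense: given a finite set, surround its points by arcs of small length $\ell$, and take a sufficiently dense finite subset of their union. Every member of $\bigcap_N\cU_N$ is clustered, which proves (ii).

Finite sets are dense in $\cK$. To each finite binary word $s$ we can therefore attach an open ball $\mathcal B_s\subset\cK$ of radius at most $2^{-|s|}$, centered at a finite set, in such a way that $\mathcal B_{s0}$ has the same center as $\mathcal B_s$, and
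$$
\overline{\mathcal B_{s0}}\subset\mathcal B_s,\qquad\overline{\mathcal B_{s1}}\subset\mathcal B_s\cap\cU_{|s|+1}.
$$
Intersecting along branches defines a continuous map $x\mapsto E(x)$ from $\{0,1\}^\NN$ to $\cK$. Let $\Sigma$ be the set of sequences that are eventually zero. Then $E(x)$ is finite for $x\in\Sigma$, and clustered for $x\notin\Sigma$.

The map $\Psi(L):=\bigcup_{x\in L}E(x)$ is continuous on the space of nonempty compact subsets of $\{0,1\}^\NN$. If $L\subset\Sigma$, then $\Psi(L)$ is countable, and otherwise it contains a clustered set. If an analytic family $\mathcal A\subset\cK$ violated (iii), then $\{L:L\subset\Sigma\}=\Psi^{-1}(\mathcal A)$ would be analytic. But, by a theorem of Hurewicz \cite[\S27.B]{Ke}, the compact subsets of a countable dense subset of $\{0,1\}^\NN$ do not form an analytic family.
\end{proof}

\end{document}
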